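\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbf W}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ovl}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Lifting representations of surface groups via socle flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field of characteristic $p$. We prove that every
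representation over $k$ of a two-dimensional Poincar\'e group lifts to the Witt
vectors $\W(k)$. This applies to fundamental groups of closed surfaces, where a
general representation was known to lift modulo $p^2$. On an orientable surface
with punctures, the lift can be chosen so that every local monodromy keeps its
Jordan type. On a closed orientable surface, every representation over $\F_p$ is
the reduction of a representation with rational entries, and with integer
entries if it is unipotent. There is no condition on $p$, on the dimension or on
the genus. The lifts are built along the socle flag, where duality removes all
obstructions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $k$ a finite field of characteristic $p$. In \cite{CDF},
Conti, Demarche and Florence study the lifting of mod $p$ representations of
local Galois groups and of surface groups, using only the duality that these
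groups have in common. For an arbitrary representation, they obtain a lift
modulo $p^2$. We show that duality gives a lift all the way to characteristic
zero, with no ramification in the coefficients.

\begin{thmA}
Let $\Gamma$ be a two-dimensional Poincar\'e group at $p$ (Definition
\ref{defPD}). For instance, $\Gamma$ may be
\begin{itemize}
\item the fundamental group of a closed aspherical surface, orientable or not;
\item the \'etale fundamental group of a smooth projective curve of genus
$\geq 1$, over an algebraically closed field of characteristic $\neq p$;
\item an infinite, finitely generated Demushkin pro-$p$-group;
\item the absolute Galois group of a non-archimedean local field of
characteristic $\neq p$.
\end{itemize}
Then, for all $d\geq 1$, every (continuous) representation $\Gamma\to\GL_d(k)$
lifts to a (continuous) representation $\Gamma\to\GL_d(\W(k))$.
\end{thmA}

The fundamental group of a punctured surface is free, so its representations
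certainly lift. The real problem there is to keep control of the monodromy
around the punctures. It is the geometric counterpart of lifting a Galois
representation without raising its level. Call a lift of a matrix
$\ovl C\in\GL_d(k)$ to $\W(k)$ \textit{minimal} if it has the same Jordan blocks
as $\ovl C$, each eigenvalue being replaced by its Teichm\"uller representative
(see Section \ref{secmin}). The main result of this paper is the following.

\begin{thmB}
Let $g,n\geq 0$, and let $\ovl A_i,\ovl B_i,\ovl C_j\in\GL_d(k)$ satisfy
\[
[\ovl A_1,\ovl B_1]\cdots[\ovl A_g,\ovl B_g]\,\ovl C_1\cdots\ovl C_n=1 .
\]
Then these matrices admit lifts $A_i,B_i,C_j\in\GL_d(\W(k))$ which satisfy the
same relation, and such that each $C_j$ is a minimal lift of $\ovl C_j$.
\end{thmB}

No irreducibility or genericity is assumed. For example, unipotent matrices over
$\F_p$ with product $1$ always lift to unipotent matrices over $\Z_p$, of the
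same Jordan types, with product $1$. On a closed orientable surface, one can
preserve the Jordan type along any family of disjoint simple closed curves
(Corollary \ref{coroglue}).

Once the simple constituents have been lifted, the construction only involves
linear algebra. It can therefore be carried out over a number ring.

\begin{thmC}
Let $\Gamma$ be the fundamental group of a closed connected orientable surface.
\begin{enumerate}
\item Every representation $\Gamma\to\GL_d(\F_p)$ lifts to $\GL_d(\Z_{(p)})$.
\item Every triangularizable representation $\Gamma\to\GL_d(\F_q)$ lifts to
$\GL_d(\Z[\mu_{q-1}])$, where $\Z[\mu_{q-1}]\subset\W(\F_q)$.
\item Every unipotent representation $\Gamma\to\GL_d(\F_p)$ lifts to a unipotent
representation $\Gamma\to\GL_d(\Z)$.
\end{enumerate}
\end{thmC}

We do not know whether every representation $\Gamma\to\SL_d(\F_p)$ lifts to
$\SL_d(\Z)$; see Remark \ref{remZ}.

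The three theorems rest on one observation. By duality, all extensions of
$\ovl M$ by $\ovl N$ lift, provided that all homomorphisms from $\ovl N$ to (a
twist of) $\ovl M$ lift. If $\ovl N$ is semisimple, such a homomorphism only
sees the socle of $\ovl M$. Hence a representation can be lifted one layer of
its socle flag at a time, as long as consecutive layers are lifted in a
compatible way (Theorem \ref{thmsocle}). For Theorem B, this is applied in a
larger category, whose objects remember the Jordan types.

\subsection*{Comparison with earlier work}

For local fields, lifts modulo $p^2$ were constructed by B\"ockle \cite{Bo}, and
lifts to possibly ramified extensions of $\W(k)$ by Emerton--Gee \cite{EG} and
B\"ockle--Iyengar--Pa\v{s}k\={u}nas \cite{BIP}. The existence of a lift to
$\W(k)$ is a recent theorem of Luo \cite{Lu}. Thus, the last item of Theorem A
is known, and no novelty is claimed for it. Over general fields, even lifts
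modulo $p^2$ may fail to exist, by Merkurjev--Scavia \cite{MS}.

For closed orientable surfaces, \cite{CDF} treats arbitrary representations
modulo $p^2$. Modulo higher powers of $p$, it treats unipotent representations,
and those having a unique complete invariant flag. It also records Esnault's
remark that an absolutely irreducible representation is a smooth point of the
character variety, and so lifts to $\W(k)$. The pattern of twists used in
Section \ref{secsocle} is that of the wound Kummer flags of \cite{CDF}. The same
paper asks for a proof of liftability based on the standard presentation of the
surface group. Section \ref{secmono}, with $n=0$, provides one.

Several ingredients come from elsewhere. Minimal lifts of a single matrix are
those of Clozel--Harris--Taylor \cite[Section 2.4.4]{CHT}. Recording a Jordan
type by a chain of linear maps goes back to Kraft--Procesi \cite{KP}. The
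algebra of Section \ref{secmono} is a variant of the multiplicative
preprojective algebras of Crawley-Boevey--Shaw \cite{CBS}, and Lemma
\ref{lemperp} is a variant of computations made there and in \cite{Go}.
Removing a part of the socle, so that the dimension of an extension group is
under control, is the device behind the crystal structure on nilpotent
varieties \cite{L,KS}. Finally, item (1) of Theorem C uses the rationality
theorem of \cite{RBC}.

\section{Notation and conventions}

Write $\W=\W(k)$ and $\W_r=\W/p^r$. The letter $R$ stands for $\W$, or for a
Dedekind subring of $\W$ which surjects onto $k$. Until Section \ref{secQ}, the
reader may take $R=\W$. We set $[A,B]=ABA^{-1}B^{-1}$.

Let $\Lambda$ be an $R$-algebra, and put $\ovl\Lambda=\Lambda\otimes_Rk$. All
$\ovl\Lambda$-modules are finite-dimensional over $k$. A
\textit{$\Lambda$-bundle} is a $\Lambda$-module $M$ which is free of finite rank
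over $R$. Its reduction is $\ovl M=M\otimes_Rk$. A \textit{lift} of a
$\ovl\Lambda$-module $V$ is a $\Lambda$-bundle $M$, with an isomorphism
$\ovl M\simeq V$. The lift is \textit{good} if
$\End_\Lambda(M)\to\End_{\ovl\Lambda}(V)$ is surjective.

The main example is the group algebra $\Lambda=R[\Gamma]$. The group $\Gamma$ is
abstract or profinite. In the second case $R=\W$, and all actions and cochains
are continuous. If $R=\W$ and a character $\chi\colon\Gamma\to\Z_p^\times$ is
given, $M(i)$ denotes the twist of $M$ by $\chi^i$. In all other situations,
$M(i)$ just means $M$.

\subsection{Socle flags}
The socle of a $\ovl\Lambda$-module is the sum of its simple submodules. The
\textit{socle flag} of $V$ is the filtration
\[
0=V_0\subset V_1\subset\dots\subset V_h=V,
\]
in which $V_i/V_{i-1}$ is the socle of $V/V_{i-1}$.

\subsection{Minimal lifts}\label{secmin}
An automorphism $C$ of a finite free $\W$-module is \textit{minimal} if
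$C=s(1+\nu)$, where $s$ has finite order prime to $p$, the endomorphism $\nu$ is
nilpotent and commutes with $s$, and the cokernel of $\nu^l$ is free for every
$l\geq 1$.

After an unramified extension of $\W$, the module is the direct sum of the
eigenspaces of $s$. The last condition says that, on each of them, $\nu^l$ has
the same rank as its reduction. This is the description given in the
Introduction.

\section{Poincar\'e groups and the Kummer property}\label{secPD}

In this section, we isolate the two properties needed for lifting, and we check
them for Poincar\'e groups.

\begin{defi}\label{defK}
The algebra $\Lambda$ has the \emph{Kummer property} if the following holds for
all $\Lambda$-bundles $M$ and $N$. Assume that
\[
\Hom_\Lambda(N,M(1))\longrightarrow\Hom_{\ovl\Lambda}(\ovl N,\ovl M(1))
\]
is surjective. Then every extension of $\ovl\Lambda$-modules
$0\to\ovl N\to V\to\ovl M\to 0$ is isomorphic to the reduction of an extension
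of $\Lambda$-bundles $0\to N\to\ast\to M\to 0$.
\end{defi}

For $\Lambda=\Z_p[\Gamma]$, $M=\Z_p$ and $N=\Z_p(1)$, the conclusion is that
$H^1(\Gamma,\Z_p(1))\to H^1(\Gamma,\F_p(1))$ is onto, as in Kummer theory.

\begin{defi}\label{defPD}
Say that $\Gamma$ is a \emph{two-dimensional Poincar\'e group at $p$} if there
are a character $\chi\colon\Gamma\to\Z_p^\times$ and an isomorphism
$H^2(\Gamma,\Q_p/\Z_p(1))\simeq\Q_p/\Z_p$, such that the cup-product
\[
H^2(\Gamma,P)\times H^0\big(\Gamma,\Hom(P,\Q_p/\Z_p(1))\big)
\longrightarrow\Q_p/\Z_p
\]
is a perfect pairing, for every finite $p$-primary $\Gamma$-module $P$.
\end{defi}

This is only a part of the usual definition: duality in degree one will not be
used. The groups listed in Theorem A are examples. For surfaces and for curves,
which are $K(\pi,1)$'s, this is Poincar\'e duality; $\chi$ is the orientation
character in the first case, and is trivial in the second. For Demushkin groups
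and for local fields, see \cite[I.4.5 and II.5.2]{Se} and
\cite[Chapter VII]{NSW}.

In the rest of this section, $\Gamma$ is such a group, and
$\Lambda=\W[\Gamma]$. Using the trace of $\W$ over $\Z_p$, we identify the
Pontryagin dual of a finite free $\W_r$-module with its $\W_r$-linear dual.

\begin{prop}\label{propK}
The algebra $\W[\Gamma]$ has the Kummer property.
\end{prop}

\begin{proof}
Let $M$ and $N$ satisfy the assumption of Definition \ref{defK}. Set
$P=\Hom_\W(M,N)$, so that $P^\vee(1)=\Hom_\W(N,M(1))$. For $r\geq 1$, consider
the exact sequence
\[
0\longrightarrow\ovl P\xrightarrow{\ p^r\ }P/p^{r+1}\longrightarrow P/p^r
\longrightarrow 0 .
\]
The map $H^2(\Gamma,\ovl P)\to H^2(\Gamma,P/p^{r+1})$ is dual to the reduction
\[
H^0(\Gamma,P^\vee(1)/p^{r+1})\longrightarrow H^0(\Gamma,\ovl P^\vee(1)).
\]
The latter is surjective by assumption, so the former is injective. Therefore
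$H^1(\Gamma,P/p^{r+1})\to H^1(\Gamma,P/p^r)$ is surjective. Coboundaries lift as
well, so every $1$-cocycle with values in $P/p^r$ lifts to $P/p^{r+1}$. Passing
to the limit, every $1$-cocycle with values in $\ovl P$ lifts to $P$. These
cocycles describe the extensions in question.
\end{proof}

For simple modules, some care is needed when $p$ divides the dimension, or when
the module is isomorphic to its twist. Both difficulties disappear upon working
over a suitable commutative algebra of operators.

\begin{prop}\label{propsimple}
Every simple $k[\Gamma]$-module $S$ has a good lift.
\end{prop}

\begin{proof}
The ring $k'=\End_{k[\Gamma]}(S)$ is a finite division ring, hence a field. Let
$\Gamma$ act on $\End_k(S)$ by conjugation. Among the commutative
$\Gamma$-stable subalgebras of $\End_k(S)$ containing $k'$, choose a maximal one
$L$.

If $\mathfrak n$ is the nilradical of $L$, then $\mathfrak nS$ is a proper
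submodule of $S$. Thus $\mathfrak n=0$, and $L$ is a product of finite fields.
The sum of a $\Gamma$-orbit of primitive idempotents of $L$ is a non-zero
idempotent of $k'$, so there is only one orbit. It follows that $S$ is a free
$L$-module, say of rank $e$. In a basis, the semilinear action of $\Gamma$ on
$S$ is given by a $1$-cocycle $u_1\colon\Gamma\to\GL_e(L)$. The group $\Gamma$
acts on $\W(L)$ by functoriality, and the Teichm\"uller representative of
$\det u_1$ is a $1$-cocycle $c\colon\Gamma\to\W(L)^\times$.

Suppose that $u_1$ has been lifted to a $1$-cocycle
$u_r\colon\Gamma\to\GL_e(\W_r(L))$, with determinant $c$ modulo $p^r$. Lift it
to a cochain with values in $\GL_e(\W_{r+1}(L))$, with determinant $c$ modulo
$p^{r+1}$. The obstruction to correcting this cochain into a cocycle, with the
same determinant, is a class in $H^2(\Gamma,\mathfrak{sl}_L(S))$. Through the
form $(X,Y)\mapsto\tr_{L/\F_p}\tr_L(XY)$, the dual of $\mathfrak{sl}_L(S)$ is
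$\End_L(S)/L$. Hence the obstruction group is dual to
\[
H^0\big(\Gamma,(\End_L(S)/L)(1)\big).
\]
Let $X\in\End_L(S)$ represent an element of this group. Then
$\gamma X\gamma^{-1}\in\F_p^\times X+L$ for all $\gamma\in\Gamma$, so the
commutative algebra $L[X]$ is $\Gamma$-stable. By maximality, $X\in L$. The
obstruction group is therefore zero.

In the limit, we get a semilinear action of $\Gamma$ on $\W(L)^e$, which lifts
$S$. It commutes with $\W(k')\subset\W(L)$, so this lift is good.
\end{proof}

\section{Lifting socle flags}\label{secsocle}

In this section, $\Lambda$ is an $R$-algebra with the Kummer property. Let
$\mathcal S$ be a set of isomorphism classes of simple $\ovl\Lambda$-modules,
stable under $S\mapsto S(\pm1)$. Assume that each $S\in\mathcal S$ has a good
lift, and fix one, denoted by $\widetilde S$.

\begin{defi}
Let $T=\bigoplus_\alpha S_\alpha$ be a finite direct sum of members of
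$\mathcal S$. For $i\in\Z$, define a lift of $T$ by
\[
T^{[i]}=\bigoplus_\alpha\widetilde{S_\alpha(i)}(-i).
\]
\end{defi}

\begin{lem}\label{lemlayers}
Let $T$ and $T'$ be two such sums. Every homomorphism $T\to T'(1)$ lifts to a
homomorphism $T^{[i]}\to T'^{[i+1]}(1)$.
\end{lem}

\begin{proof}
By additivity, assume that $T$ and $T'$ are simple. If $T$ and $T'(1)$ are not
isomorphic, there is nothing to lift. Otherwise, put $S=T(i)\simeq T'(i+1)$.
Both $T^{[i]}$ and $T'^{[i+1]}(1)$ are then equal to $\widetilde S(-i)$, and we
conclude because $\widetilde S$ is a good lift.
\end{proof}

\begin{thm}\label{thmsocle}
Let $V$ be a $\ovl\Lambda$-module, whose composition factors belong to
$\mathcal S$. Let $(V_i)_{0\leq i\leq h}$ be its socle flag, and set
$T_i=V_i/V_{i-1}$. Then $V$ has a lift $M$, equipped with a flag of sub-bundles
$(M_i)$ lifting $(V_i)$, such that
\[
M_i/M_{i-1}\simeq T_i^{[i]}\qquad(1\leq i\leq h).
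\]
\end{thm}

\begin{proof}
We construct such a lift of $V/V_{i-1}$, by descending induction on $i$. For
$i=h$, take $T_h^{[h]}$. Let $i<h$, and let $Q$ be the lift of $V/V_i$ that has
already been built. It contains $T_{i+1}^{[i+1]}$ as a sub-bundle, which lifts
the socle $T_{i+1}$ of $V/V_i$. Put $N=T_i^{[i]}$.

Since $\ovl N=T_i$ is semisimple, any homomorphism $\ovl N\to\ovl Q(1)$ takes
values in the socle $T_{i+1}(1)$ of $\ovl Q(1)$. By Lemma \ref{lemlayers}, it
lifts to a homomorphism
\[
N\longrightarrow T_{i+1}^{[i+1]}(1)\subset Q(1).
\]
The Kummer property thus applies to $Q$ and $N$. It shows that the extension
\[
0\longrightarrow T_i\longrightarrow V/V_{i-1}\longrightarrow V/V_i
\longrightarrow 0
\]
lifts to an extension of $Q$ by $N$. The middle term is the required lift of
$V/V_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{propK} and \ref{propsimple}, Theorem \ref{thmsocle} applies
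to $\W[\Gamma]$, with $\mathcal S$ the set of all simple modules. It gives a
lift $M$ of $V=k^d$. It remains to lift the standard basis of $V$ to a basis
of $M$.
\end{proof}

\begin{rem}
Suppose that $k=\F_p$, that all $T_i$ are one-dimensional, and that the
$\widetilde S$ are Teichm\"uller lifts. Then $(M_i)$ reduces modulo each $p^r$
to a wound Kummer flag in the sense of \cite{CDF}. In general, Theorem
\ref{thmsocle} makes no claim about invariant flags other than the socle flag.
\end{rem}

\begin{ex}
In Theorem A, the field $k$ cannot be replaced by $\Z/p^2$. Let $\Gamma$ be the
fundamental group of a closed orientable surface of genus $\geq 1$. Pick
matrices $X$ and $Y$ over $\F_p$ which do not commute. Send the first two
standard generators of $\Gamma$ to $1+pX$ and $1+pY$, and the others to $1$.
This is a representation modulo $p^2$. However these matrices are lifted modulo
$p^3$, the product of commutators equals $1+p^2(XY-YX)\neq 1$.
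\end{ex}

\section{Lifting with prescribed local monodromy}\label{secmono}

The Jordan type of an extension is not determined by those of its two ends. To
prove Theorem B, we therefore make the Jordan types a part of the module. In
this section, the twist is trivial. Fix $g,n\geq 0$, an integer $w\geq 1$, and
an integer $m\geq 1$ prime to $p$.

\subsection{Chained modules}

\begin{defi}\label{defchain}
Let $D$ be a local $\W$-algebra. A \emph{prechain} over $D$ consists of the
following data.
\begin{itemize}
\item A finite free $D$-module $V$, with automorphisms $A_i,B_i$, for
$1\leq i\leq g$.
\item For $1\leq j\leq n$, finite free $D$-modules
$V_{j,0}=V,\ V_{j,1},\dots,V_{j,w}$, each of them equipped with an automorphism
$s_j$ such that $s_j^m=1$.
\item For $1\leq j\leq n$ and $1\leq l\leq w$, linear maps
\[
a_{j,l}\colon V_{j,l-1}\longrightarrow V_{j,l},\qquad
b_{j,l}\colon V_{j,l}\longrightarrow V_{j,l-1},
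\]
commuting with $s_j$, such that $x_{j,l}=1+b_{j,l}a_{j,l}$ and
$y_{j,l}=1+a_{j,l}b_{j,l}$ are invertible.
\end{itemize}
Put $x_{j,w+1}=1$ and $C_j=s_jx_{j,1}\in\GL(V)$. Define
\[
\mu_0=[A_1,B_1]\cdots[A_g,B_g]\,C_1\cdots C_n,\qquad
\mu_{j,l}=x_{j,l+1}\,y_{j,l}^{-1}\quad(1\leq l\leq w).
\]
A \emph{chained module} is a prechain for which $\mu_0$ and all $\mu_{j,l}$ are
equal to $1$.
\end{defi}

A morphism is a family of linear maps, on $V$ and on the $V_{j,l}$, commuting
with all the structure maps. Let $\Lambda$ be the $\W$-algebra given by the
above generators and relations, with one idempotent for $V$ and one for each
$V_{j,l}$, $l\geq 1$. Chained modules over $k$ are the same as
$\ovl\Lambda$-modules, and chained modules over $\W$ are the same as
$\Lambda$-bundles.

In a chained module, $a_{j,l}b_{j,l}=b_{j,l+1}a_{j,l+1}$ for $l<w$, and
$a_{j,w}b_{j,w}=0$. Setting $\nu_j=b_{j,1}a_{j,1}$, we deduce that
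\begin{equation}\label{eqnu}
C_j=s_j(1+\nu_j),\qquad
\nu_j^{\,l}=b_{j,1}\cdots b_{j,l}\,a_{j,l}\cdots a_{j,1}\quad(l\leq w),\qquad
\nu_j^{\,w+1}=0 .
\end{equation}

The tuple $\mu=(\mu_0,(\mu_{j,l}))$ belongs to
\[
\mathfrak e=\End_D(V)\oplus\bigoplus_{j,\ l\geq 1}\End_{D[s_j]}(V_{j,l}).
\]
Since $m$ is invertible, the trace pairing between $s_j$-equivariant maps in
opposite directions is perfect. In particular, the sum of the trace forms is a
perfect pairing on $\mathfrak e$.

A \textit{variation} of a prechain is a tuple
$t=(X_i,Y_i,Z_j,\alpha_{j,l},\beta_{j,l})$. Here $X_i,Y_i,Z_j$ are endomorphisms
of $V$, while $\alpha_{j,l}$ and $\beta_{j,l}$ are $s_j$-equivariant maps with
the same source and target as $a_{j,l}$ and $b_{j,l}$. For $\epsilon$ of square
zero, \textit{applying $\epsilon t$} means making the substitutions
\[
A_i\mapsto(1+\epsilon X_i)A_i,\quad B_i\mapsto B_i(1+\epsilon Y_i),\quad
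a_{j,l}\mapsto a_{j,l}+\epsilon\alpha_{j,l},\quad
b_{j,l}\mapsto b_{j,l}+\epsilon\beta_{j,l},
\]
and then transporting $(s_j|_V,a_{j,1},b_{j,1})$ by the automorphism
$1+\epsilon Z_j$ of $V$. The result is again a prechain. Variations form a
finite free $D$-module $\mathfrak t$. If we start from a chained module, the new
value of $\mu$ is $1+\epsilon\,d\mu(t)$, for a linear map
\[
d\mu\colon\mathfrak t\longrightarrow\mathfrak e .
\]
The formation of $\mathfrak t$, $\mathfrak e$ and $d\mu$ commutes with base
change. The next lemma replaces Poincar\'e duality.

\begin{lem}\label{lemperp}
For a chained module over a perfect field, the orthogonal of the image of $d\mu$
in $\mathfrak e$ is the algebra of endomorphisms of the chained module.
\end{lem}

\begin{proof}
Let $\phi=(\phi_0,(\phi_{j,l}))\in\mathfrak e$, and set $\phi_{j,0}=\phi_0$.
Write $\mu_0=K_1\cdots K_{g+n}$, the factors being the commutators and the
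$C_j$, and put $P_i=K_1\cdots K_{i-1}$. Denote first-order changes by $\delta$.
Since $\mu_0=1$, we have
\[
\tr(\phi_0\,\delta\mu_0)=
\sum_i\tr\big(P_i^{-1}\phi_0P_i\cdot\delta K_i\,K_i^{-1}\big).
\]
Since $x_{j,l+1}=y_{j,l}$, we also have
\[
\delta\mu_{j,l}=\delta x_{j,l+1}\,x_{j,l+1}^{-1}-\delta y_{j,l}\,y_{j,l}^{-1}.
\]

Assume that $\phi$ is orthogonal to the image of $d\mu$. For each $i$ and each
$Z\in\End(V)$, there is a variation which conjugates $K_i$ by $1+\epsilon Z$,
and changes neither the other factors nor the $\mu_{j,l}$. For this variation,
$\delta K_i\,K_i^{-1}=Z-K_iZK_i^{-1}$. Hence $P_i^{-1}\phi_0P_i$ commutes with
$K_i$. By induction on $i$, we get $P_i^{-1}\phi_0P_i=\phi_0$, and $\phi_0$
commutes with every $K_i$. By \eqref{eqnu}, $s_j|_V$ is the semisimple part of
$C_j$. So $\phi_0$ commutes with $s_j$ too.

Consider a factor $K=[A,B]$, and set $B'=ABA^{-1}$. The variations $X$ and $Y$
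give, respectively,
\[
\delta K\,K^{-1}=X-B'XB'^{-1},\qquad
\delta K\,K^{-1}=(AB)Y(AB)^{-1}-B'YB'^{-1}.
\]
The first formula shows that $\phi_0$ commutes with $B'$, hence with
$B=K^{-1}B'$. The second one then shows that it commutes with $AB$, hence
with $A$.

Finally, fix $j$ and $l$, and drop them from the notation for
$a,b,x,y,\alpha,\beta$. Note that $by^{-1}=x^{-1}b$ and $ax^{-1}=y^{-1}a$. The
pairing of $\phi$ with the image of the variation $\alpha$ is
\[
\tr(\phi_{j,l-1}\,b\alpha x^{-1})-\tr(\phi_{j,l}\,\alpha by^{-1})
=\tr\big(\alpha\,x^{-1}(\phi_{j,l-1}b-b\phi_{j,l})\big).
\]
For the variation $\beta$, it is
\[
\tr(\phi_{j,l-1}\,\beta ax^{-1})-\tr(\phi_{j,l}\,a\beta y^{-1})
=\tr\big(\beta\,y^{-1}(a\phi_{j,l-1}-\phi_{j,l}a)\big).
\]
All maps occurring here are $s_j$-equivariant. These expressions vanish for all
$\alpha$ and $\beta$, so $\phi$ commutes with $a$ and $b$. Thus $\phi$ is an
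endomorphism.

Conversely, if $\phi$ is an endomorphism, the same formulas show that it is
orthogonal to the image of each of the five kinds of variations.
\end{proof}

\subsection{The two lifting properties}

\begin{prop}\label{propKchain}
The algebra $\Lambda$ has the Kummer property.
\end{prop}

\begin{proof}
Let $M$ and $N$ be chained modules over $\W$. For $N\oplus M$, the modules
$\mathfrak t$ and $\mathfrak e$ split into four blocks, which $d\mu$ respects.
Denote by
\[
\partial\colon\mathfrak t(M,N)\longrightarrow\mathfrak e(M,N)
\]
the block consisting of maps from $M$ to $N$. A product of two such maps is
zero, so a variation $t\in\mathfrak t(M,N)$ can be applied with $\epsilon=1$.
This produces a prechain which is an extension of $M$ by $N$, and for which
$\mu=1+\partial(t)$. Thus, elements of $\ker(\partial)$ define extensions of
chained modules.

Over $k$, every extension of $\ovl M$ by $\ovl N$ arises in this way, from an
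element of $\ker(\partial\otimes k)$. To see this, choose a linear splitting of
$V$, and an $s_j$-equivariant splitting of each $V_{j,l}$, for $l\geq 0$. The
two splittings of $V=V_{j,0}$ differ by an automorphism $1+Z_j$. The other
components of $t$ are read off from the structure maps.

It now suffices to show that the cokernel of $\partial$ is torsion-free, for
then $\ker(\partial)\to\ker(\partial\otimes k)$ is onto. By Lemma \ref{lemperp}
over $\W[1/p]$, the rank of this cokernel equals that of $\Hom_\Lambda(N,M)$. By
the same lemma over $k$, its reduction has the dimension of
$\Hom_{\ovl\Lambda}(\ovl N,\ovl M)$. If all homomorphisms $\ovl N\to\ovl M$
lift, the first number is at least the second one. The cokernel is then free.
\end{proof}

\begin{prop}\label{propsimplechain}
Every simple $\ovl\Lambda$-module $S$ has a good lift.
\end{prop}

\begin{proof}
View $S$ as a chained module over the finite field $k'=\End(S)$. A lift to
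$\W(k')$ is then a good lift over $\W$. So we may assume that $\End(S)=k$. By
Lemma \ref{lemperp}, the image of $d\mu$ consists of all elements of
$\mathfrak e$ of total trace zero.

Suppose that $S$ has been lifted to a chained module over $\W_r$. Since $m$ is
prime to $p$, representations of $\Z/m$ and equivariant maps lift to $\W_{r+1}$.
We can therefore lift our chained module to a prechain over $\W_{r+1}$. It
satisfies $\mu=1+p^re$, where $e$ lies in the space $\mathfrak e$ attached to
$S$. Because $\det x_{j,l}=\det y_{j,l}$, we have
\[
\det\mu_0\cdot\prod_{j,l}\det\mu_{j,l}=\prod_j\det(s_j|_V).
\]
The right-hand side is an $m$-th root of unity. It is congruent to $1$ modulo
$p$, because the left-hand side is. Hence it equals $1$, and $e$ has total trace
zero. Write $e=d\mu(t)$. Applying $-p^rt$ yields a chained module over
$\W_{r+1}$, which lifts the given one. We conclude by passing to the limit.
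\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\ovl C_j=s_j(1+\ovl\nu_j)$ be the Jordan decomposition. Choose $m$ prime to
$p$, such that $s_j^m=1$ for all $j$, and take $w=d$. Put $V=k^d$ and
$V_{j,l}=\ovl\nu_j^{\,l}V$. Let $a_{j,l}$ be the map induced by $\ovl\nu_j$, and
let $b_{j,l}$ be the inclusion. Together with the $\ovl A_i$ and $\ovl B_i$,
this is a chained module over $k$.

By Propositions \ref{propKchain} and \ref{propsimplechain}, and Theorem
\ref{thmsocle}, it lifts to a chained module over $\W$. In this lift, the
$a_{j,l}$ are surjective and the $b_{j,l}$ are split injective, since this holds
modulo $p$. By \eqref{eqnu}, the image of every $\nu_j^{\,l}$ is a direct
summand. Thus $C_j$ is a minimal lift of $\ovl C_j$. The relation $\mu_0=1$ is
the required one.
\end{proof}

\subsection{Gluing}
Minimal lifts can be glued along circles, thanks to the following lemma.

\begin{lem}\label{lemunique}
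Let $(M,C)$ and $(M',C')$ be finite free $\W$-modules, equipped with minimal
automorphisms. Every isomorphism between their reductions lifts to an
isomorphism $(M,C)\simeq(M',C')$.
\end{lem}

\begin{proof}
For a suitable $m$ prime to $p$, both are modules over
$\W[s,\nu]/(s^m-1)$, and the given isomorphism commutes with $s$ and $\nu$. This
ring is a product of rings $\W(k')[\nu]$, and we may work with one factor. Write
$\ovl M=\bigoplus_\alpha k'[\nu]/(\nu^{l_\alpha})$, with generators
$\ovl v_\alpha$. The cokernel of $\nu^{l_\alpha}$ on $M$ is free, so
$\ovl v_\alpha$ lifts to an element of $M$ killed by $\nu^{l_\alpha}$. These
elements define a map
$\bigoplus_\alpha\W(k')[\nu]/(\nu^{l_\alpha})\to M$. It is an isomorphism modulo
$p$, hence an isomorphism. Do the same for $M'$, starting from the images of the
$\ovl v_\alpha$.
\end{proof}

\begin{coro}\label{coroglue}
Let $Y$ be a space obtained from finitely many compact orientable surfaces and
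finitely many circles, by attaching each boundary component to one of the
circles through a homeomorphism. Every local system of finite-dimensional
$k$-vector spaces on $Y$ lifts to $\W$, with minimal monodromy along each of the
circles.

In particular, on a closed orientable surface, a lift can be chosen to be
minimal along any finite family of disjoint simple closed curves.
\end{coro}

\begin{proof}
Apply Theorem B to each surface. Choose a minimal lift on each circle, for
instance by applying Theorem B to an annulus. By Lemma \ref{lemunique}, the
attaching isomorphisms lift.
\end{proof}

\section{Lifting to $\Q$ and to $\Z$}\label{secQ}

In this section, $\Gamma$ is the fundamental group of a closed connected
orientable surface, of genus $g\geq 1$. (In genus zero, there is nothing to
prove.) The twist is trivial.

\begin{lem}\label{lemKR}
Let $R\subset\W$ be a Dedekind subring which surjects onto $k$. Then $R[\Gamma]$
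has the Kummer property.
\end{lem}

\begin{proof}
Let $M$ and $N$ satisfy the assumption of Definition \ref{defK}. Then so do
$M\otimes_R\W$ and $N\otimes_R\W$. Put $P=\Hom_R(M,N)$. By the proof of
Proposition \ref{propK}, the map on cocycles
$Z^1(\Gamma,P\otimes_R\W)\to Z^1(\Gamma,\ovl P)$ is surjective. The module
$Z^1(\Gamma,P)$ is the kernel of a linear map $P^{2g}\to P$, and $\W$ is flat
over $R$. Hence $Z^1(\Gamma,P\otimes_R\W)=Z^1(\Gamma,P)\otimes_R\W$. As $R$
surjects onto $k$, it follows that $Z^1(\Gamma,P)\to Z^1(\Gamma,\ovl P)$ is
surjective.
\end{proof}

For $e\geq 1$, let $\mathcal X_e\subset\GL_e^{2g}$ be the reduced $\Q$-variety
defined by the equation $[A_1,B_1]\cdots[A_g,B_g]=1$. We use the following
theorem of Rapinchuk, Benyash-Krivetz and Chernousov \cite{RBC}: \textit{the
variety $\mathcal X_e$ is absolutely irreducible, and rational over $\Q$.}

\begin{prop}\label{propQ}
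Every simple $\F_p[\Gamma]$-module $S$ has a good lift over $\Z_{(p)}$.
\end{prop}

\begin{proof}
Put $k'=\End(S)$ and $e=\dim_{k'}S$. Lifting an irreducible polynomial over
$\F_p$, choose a number field $E$ in which $p$ is inert, with residue field
$k'$. Its completion at $p$ is $E_p=\W(k')[1/p]$. By Theorem A, the module $S$
lifts to a representation $\sigma\colon\Gamma\to\GL_e(\W(k'))$. We view $\sigma$
as a point of $\mathcal X_e(E_p)$.

The endomorphisms of $\sigma$ are scalar, because those of $S$ are. By Lemma
\ref{lemperp} with $n=0$, the product of commutators $\GL_e^{2g}\to\SL_e$ is
smooth at $\sigma$. So $\sigma$ is a smooth point of $\mathcal X_e$.

Let $U\subset\mathcal X_e$ be a dense open subset, isomorphic over $\Q$ to an
open subset of an affine space. By the implicit function theorem, every $p$-adic
neighbourhood of $\sigma$ meets $U(E_p)$. Moreover, $U(E)$ is dense in $U(E_p)$.
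Hence there is a point of $\mathcal X_e(E)$, with entries in $\W(k')$, which is
congruent to $\sigma$ modulo $p$. It defines an action of $\Gamma$ on
$\mathcal O^e$, where $\mathcal O=E\cap\W(k')$. The ring $\mathcal O$ is finite
free over $\Z_{(p)}$, and $\mathcal O/p=k'$. Thus $\mathcal O^e$ is a lift of
$S$. It is good, since $\mathcal O$ acts on it by endomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{lemKR}, we may apply Theorem \ref{thmsocle} in each of the
following situations.
\begin{enumerate}
\item $R=\Z_{(p)}$, and $\mathcal S$ consists of all simple modules, lifted by
Proposition \ref{propQ}.
\item $R=\Z[\mu_{q-1}]$, and $\mathcal S$ consists of the characters
$\Gamma\to\F_q^\times$, with their Teichm\"uller lifts.
\item $R=\Z$, and $\mathcal S$ consists of the trivial module $\F_p$, lifted
by $\Z$.
\end{enumerate}
In each case, we obtain a lift $M$ of the given module $k^d$. It remains to find
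a basis of $M$ which reduces to the standard one. In cases (1) and (2), this is
possible because $\GL_d(R)\to\GL_d(k)$ is surjective.

In case (3), $M$ is an iterated extension of trivial modules. Pick a basis
$v_1,\dots,v_d$ of $M$, in which $\Gamma$ acts by unipotent upper triangular
matrices. For an integer $a$ prime to $p$, the sublattice with basis
$v_1,\dots,v_{d-1},av_d$ is $\Gamma$-stable, and has the same reduction as $M$.
For a suitable $a$, this basis reduces to a basis of $\F_p^d$ of determinant
$1$. We conclude using the surjectivity of $\SL_d(\Z)\to\SL_d(\F_p)$.
\end{proof}

\begin{rem}\label{remZ}
The same proof shows that an $\F_p[\Gamma]$-module lifts to $\Z$, as soon as
each of its composition factors has a good lift over $\Z$. For simple modules,
the existence of an integral lift is a problem of strong approximation on
representation varieties. Proposition \ref{propQ} only uses weak approximation,
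and leaves this problem open.
\end{rem}

\begin{thebibliography}{NSW}

\bibitem[Bo]{Bo} G. B\"ockle, \textit{Lifting mod $p$ representations to
characteristics $p^2$}, J. Number Theory 101 (2003).

\bibitem[BIP]{BIP} G. B\"ockle, A. Iyengar, V. Pa\v{s}k\={u}nas, \textit{On
local Galois deformation rings}, Forum Math. Pi 11 (2023).

\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \textit{Automorphy for some
$l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math.
IH\'ES 108 (2008).

\bibitem[CDF]{CDF} A. Conti, C. Demarche, M. Florence, \textit{Lifting Galois
representations via Kummer flags}, arXiv:2403.08888.

\bibitem[CBS]{CBS} W. Crawley-Boevey, P. Shaw, \textit{Multiplicative
preprojective algebras, middle convolution and the Deligne--Simpson problem},
Adv. Math. 201 (2006).

\bibitem[EG]{EG} M. Emerton, T. Gee, \textit{Moduli stacks of \'etale
$(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of
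Math. Studies 215, 2023.

\bibitem[Go]{Go} W. Goldman, \textit{The symplectic nature of fundamental groups
of surfaces}, Adv. Math. 54 (1984).

\bibitem[KS]{KS} M. Kashiwara, Y. Saito, \textit{Geometric construction of
crystal bases}, Duke Math. J. 89 (1997).

\bibitem[KP]{KP} H. Kraft, C. Procesi, \textit{Closures of conjugacy classes of
matrices are normal}, Invent. Math. 53 (1979).

\bibitem[Lu]{Lu} Y. Luo, \textit{Lifting mod $p$ Galois representations over
local fields}, arXiv:2610.38581.

\bibitem[L]{L} G. Lusztig, \textit{Quivers, perverse sheaves, and quantized
enveloping algebras}, J. Amer. Math. Soc. 4 (1991).

\bibitem[MS]{MS} A. Merkurjev, F. Scavia, \textit{The lifting problem for Galois
representations}, arXiv:2501.18906.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \textit{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem[RBC]{RBC} A. Rapinchuk, V. Benyash-Krivetz, V. Chernousov,
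\textit{Representation varieties of the fundamental groups of compact orientable
surfaces}, Israel J. Math. 93 (1996).

\bibitem[Se]{Se} J.-P. Serre, \textit{Galois cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
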